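\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\Geo}{\mathrm{Geo}}
\newcommand{\eps}{\varepsilon}

\title{The Detection Threshold for Random Geometric Graphs at Every Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In the spherical random geometric graph, $n$ independent uniform points of $\mathbb S^{d-1}$ are joined when their inner product exceeds the level giving edge density $p$. Bubeck, Ding, Eldan and R\'acz showed that for fixed $p$ this graph becomes indistinguishable from $G(n,p)$ at $d\asymp n^3$, and conjectured the threshold $d\asymp\log^3n$ for $p=c/n$. We prove that for all $1/n\le p\le 1/2$ the total variation distance between the two models is $O\big((np\log(1/p))^{3/2}d^{-1/2}\big)$. This confirms their conjecture and its extension to all intermediate densities, with no logarithmic loss. The same bound holds on flat tori and on the Hamming cube. We also determine the threshold in the noisy model of Liu and R\'acz.
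\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Random geometric graphs are a basic model for networks whose edges reflect hidden features of the vertices. For $d\ge2$ and $p\in(0,1)$, the law $\Geo(n,p,d)$ is defined as follows. Sample independent uniform points $x_1,\dots,x_n\in\mathbb S^{d-1}$, and join $u$ to $v$ when
\[
\sqrt d\,\langle x_u,x_v\rangle\ge\tau,
\]
where $\tau=\tau(p,d)$ is chosen so that this event has probability $p$. Only the graph is observed. Devroye, Gy\"orgy, Lugosi and Udina \cite{DGLU} showed that when $d$ is very large, its law is close in total variation to the Erd\H{o}s--R\'enyi law $G(n,p)$. The \emph{detection problem} asks for the dimension at which this happens.

Bubeck, Ding, Eldan and R\'acz \cite{BDER} proved that the answer for fixed $p$ is $d\asymp n^3$. For $p=c/n$ they showed that counting triangles detects the geometry when $d\ll\log^3n$, and conjectured that no test succeeds when $d\gg\log^3n$. More generally, for $c/n\le p\le1/2$, signed triangle counts show that
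\begin{equation}\label{eq:known}
\TV\big(\Geo(n,p,d),G(n,p)\big)\to1\qquad\text{if}\quad d\ll\big(np\log(1/p)\big)^3;
\end{equation}
see \cite{BDER,LMSY}. The general form of the conjecture, formulated in \cite{LMSY}, is that \eqref{eq:known} is sharp at every density.

The proof for fixed $p$ compares the entire Gram matrix of the points to a Gaussian matrix. That comparison is false for $d\ll n^3$, so for sparse graphs one must use the information lost in thresholding. Brennan, Bresler and Nagaraj \cite{BBN} were the first to do so. Liu, Mohanty, Schramm and Yang \cite{LMSY} then proved indistinguishability for $d\ge n^3p^2\,\mathrm{polylog}(n)$, and for $d\gtrsim\log^{36}n$ when $p=c/n$. Bangachev and Bresler \cite{BBfourier} obtained the conjectured exponent for low-degree polynomial tests. The strongest result known to us is due to Du, Mao, Sun, Wu and Xu \cite{DMSWX}, who proved the conjecture under the additional assumption $d\ge(1+\eps)n$. This settles the range $p\gtrsim n^{-2/3}/\log n$. For sparser graphs the conjectured threshold lies below $n$, where the Gram matrix is singular.

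\subsection{Main Results}

Our first theorem proves the conjecture with no assumption relating $d$ to $n$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $n,d\ge2$ and $0<p\le1/2$,
\begin{equation}\label{eq:main}
\TV\big(\Geo(n,p,d),G(n,p)\big)\le C\sqrt{\frac{\big(\max(np,1)\log(1/p)\big)^3}{d}}.
\end{equation}
\end{theorem}

Together with \eqref{eq:known}, this shows that the threshold is $d\asymp(np\log(1/p))^3$ throughout $c/n\le p\le1/2$. Table~\ref{tab} compares it with the earlier bounds.

\begin{table}[h]
\centering
\begin{tabular}{|l||l|l|}
\hline
Density & Earlier work & Theorem~\ref{thm:main}\\
\hline
$p$ fixed & $d\gg n^3$ \cite{BDER} & $d\gg n^3$\\
$p=n^{-a}$, $0<a\le2/3$ & $d\gg n^{3-3a}\log^3n$ \cite{DMSWX} & $d\gg n^{3-3a}\log^3n$\\
$p=n^{-a}$, $2/3<a<1$ & $d\ge(1+\eps)n$ \cite{DMSWX} & $d\gg n^{3-3a}\log^3n$\\
$p=c/n$ & $d\gtrsim\log^{36}n$ \cite{LMSY} & $d\gg\log^3n$\\
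\hline
\end{tabular}
\caption{Conditions under which $\Geo(n,p,d)$ and $G(n,p)$ are indistinguishable.}
\label{tab}
\end{table}

Next let $\Geo(n,p,d,q)$ be the noisy model in which, given the points, the edges are independent with probabilities $(1-q)p+q1_{\{\sqrt d\langle x_u,x_v\rangle\ge\tau\}}$. For fixed $p$, Liu and R\'acz \cite{LR} proved that its distance from $G(n,p)$ tends to $1$ if $d\ll n^3q^6$, and to $0$ if $nq\to0$ or $d\gg n^3q^2$. They left the intermediate regime open. (Sharp thresholds for smooth connection functions are studied in \cite{MWX}.) We show that the threshold is $d\asymp n^3q^6$.

\begin{theorem}\label{thm:noise}
For each $p\in(0,1/2]$ there is $C_p$ such that for all $n,d\ge2$ and $q\in(0,1]$,
\[
\TV\big(\Geo(n,p,d,q),G(n,p)\big)\le C_p\sqrt{n^3q^6/d}.
\]
\end{theorem}

Densities above $1/2$ are covered by Remark~\ref{rem:complement}. The method also applies without rotational symmetry. On the flat torus with the $L_\gamma$ metric, for fixed $\gamma<\infty$, detection is known to be possible for $d\ll n^3p^3$ and impossible for $d\ge n^3p^2\,\mathrm{polylog}(n)$; see \cite{BGPS} and the earlier work \cite{BBtorus}. Our last theorem closes this gap up to logarithmic factors.

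\begin{theorem}\label{thm:torus}
Fix $\gamma\in[1,\infty)$. Sample $n$ independent uniform points from $(\mathbb R/\mathbb Z)^d$ with the $L_\gamma$ metric, or from $\{0,1\}^d$ with the Hamming metric. Join two points when their distance is at most a given radius, and suppose the resulting edge probability is $p\in(0,1/2]$. Then the bound \eqref{eq:main} holds for this graph, with $C$ depending only on $\gamma$.
\end{theorem}

This paper proves upper bounds on total variation. The matching tests are the known ones quoted above, and we do not determine the limiting distance when $d$ is of the critical order. In Section~\ref{sec:approach} we reduce Theorems~\ref{thm:main} and~\ref{thm:noise} to estimates involving at most four points. These are proved in Sections~\ref{sec:M0} and~\ref{sec:cycles}. Section~\ref{sec:torus} proves Theorem~\ref{thm:torus}.

\section{Preliminaries}

For a vector $M=(M_e)$ of numbers in $[0,1]$ indexed by pairs of vertices, let $P_M$ be the law of the graph with independent edges of probabilities $M_e$. Let $\Delta$ be a random vector such that $M_e+\Delta_e\in[0,1]$, with $\Delta_e=0$ whenever $M_e\in\{0,1\}$. Let $\Delta'$ be an independent copy. With the convention $0/0=0$,
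\begin{equation}\label{eq:twocopy}
4\,\TV\big(\E P_{M+\Delta},P_M\big)^2\le\E\prod_e\left(1+\frac{\Delta_e\Delta'_e}{M_e(1-M_e)}\right)-1.
\end{equation}
Indeed, the density of $P_{M+\Delta}$ with respect to $P_M$ at the graph with edge indicators $(A_e)$ is
\[
\prod_e\left(1+\frac{\Delta_e(A_e-M_e)}{M_e(1-M_e)}\right).
\]
Integrating the product of two such densities shows that the right side of \eqref{eq:twocopy} is the chi-squared divergence of the mixture. The inequality is then Cauchy--Schwarz.

A \emph{kernel} is a bounded symmetric measurable function of two points in a probability space. Throughout, $x,y,x_1,x_2,\dots$ are independent samples from this space. For a $[0,1]$-valued kernel $K$, let $G(n,K)$ be the law of the graph whose edges, given $x_1,\dots,x_n$, are independent with probabilities $K(x_u,x_v)$. Coupling the edges one at a time gives
\begin{equation}\label{eq:couple}
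\TV\big(G(n,K),G(n,K')\big)\le n^2\,\E|K(x,y)-K'(x,y)|.
\end{equation}
For a kernel $w$ and $k\ge3$, define the expected weight of a $k$-cycle by
\[
\cyc_k(w)=\E\big[w(x_1,x_2)w(x_2,x_3)\cdots w(x_k,x_1)\big].
\]

\subsection{Intuition Based on an Entropy Budget}

Our starting point is Sellke's proof of cutoff for asymmetric riffle shuffles \cite{Sellke}. He writes the shuffled deck as a mixture over a hidden graph, discards atypical hidden graphs, and bounds the distance to uniformity by the interaction of two independent copies. The resulting exponential moment is reduced to a first moment by exploring the hidden graphs sequentially. Two-copy bounds such as \eqref{eq:twocopy} are classical in statistics \cite{IS}, and were applied to mixing times by Miller and Peres \cite{MP}.

Here the hidden structure is the point configuration, and a direct use of \eqref{eq:twocopy} fails. With probability $e^{-O(nd)}$ all points fall in one small cap and the graph is complete. This event alone makes the chi-squared divergence enormous when $d\ll n$. We therefore put the exploration first, and apply the two-copy bound conditionally at each of its steps.

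We begin by revealing the absolute values of all coordinates. Then we reveal the signs, one coordinate at a time, simultaneously for all vertices. At each stage we form the graph with \emph{independent} edges having the current conditional edge probabilities. One step changes the probability of the edge $uv$ from $M_{uv}$ to $M_{uv}+\delta_{uv}\eps_u\eps_v$, where the $\eps_u$ are fresh signs. Two copies of these signs interact only through cycles, with edge weights
\[
w_{uv}=\frac{\delta_{uv}^2}{M_{uv}(1-M_{uv})}.
\]
The two copies share their past. Hence we can discard pasts with large total cycle weight at the cost of their probability, and a first moment suffices.

The following heuristic explains the threshold. The weight $w_{uv}$ is comparable to the entropy that the edge $uv$ loses in the step. An edge has entropy of order $p\log(1/p)$ in total. If this is spread evenly over $d$ steps, then in each step the triangles have total weight of order $(np\log(1/p)/d)^3$. Taking square roots and summing over the $d$ steps gives \eqref{eq:main}. In truth the last steps reveal more than their share, but not enough to change the order of the sum.

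Replacing coordinates one at a time is Lindeberg's method. Brennan, Bresler and Huang \cite{BBH} combined it with chi-squared bounds to compare anisotropic Wishart matrices with Gaussian matrices. We interpolate instead along the martingale of conditional edge probabilities, in the spirit of stochastic localization \cite{Eldan}. This keeps the sparsity of the graph visible at every step.

\subsection{Notation}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ for an absolute constant $C$. In Section~\ref{sec:torus}, constants may depend on $\gamma$. The standard Gaussian tail is denoted by $\overline\Phi$. Set
\[
\ell=\log(1/p),\qquad\eta=d^{-1/3},\qquad\theta=\sqrt{\ell\eta}.
\]
Our estimates will be proved under the assumption
\begin{equation}\label{eq:small}
0<p\le1/2,\qquad\theta\le\theta_0,
\end{equation}
where $\theta_0$ is a sufficiently small constant. This forces $d$ to be large. Since $p=e^{-\theta^2/\eta}$, it also gives
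\begin{equation}\label{eq:negligible}
e^{-1/(4\eta)}\lesssim(p/d)^4.
\end{equation}
The standard cap bound $\PP[\langle x,y\rangle\ge t]\le e^{-dt^2/2}$, valid for $t\ge0$, shows that $0\le\tau\le\sqrt{2\ell}$.

For $x,y\in\mathbb S^{d-1}$ with coordinates $x[i],y[i]$, and for $0\le j\le d$, define
\[
b_i=\sqrt d\,\big|x[i]y[i]\big|,\qquad S_j=\sqrt d\sum_{i\le j}x[i]y[i],\qquad\sigma_j^2=\sum_{i>j}b_i^2.
\]
Let $\zeta_1,\zeta_2,\dots$ be independent uniform signs. Averaging over these signs only, define the kernels
\[
M_j=\PP^\zeta\Big[S_j+\sum_{i>j}b_i\zeta_i\ge\tau\Big],\qquad
\delta_j=\E^\zeta\Big[\zeta_{j+1}1_{\{S_j+\sum_{i>j}b_i\zeta_i\ge\tau\}}\Big],\qquad
w_j=\frac{\delta_j^2}{M_j(1-M_j)},
\]
the last two for $j<d$. Then $G(n,M_d)=\Geo(n,p,d)$, and almost surely
\begin{equation}\label{eq:step}
M_{j+1}(x,y)=M_j(x,y)+\delta_j(x,y)\,\mathrm{sign}(x[j+1])\,\mathrm{sign}(y[j+1]).
\end{equation}
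The kernels $M_j$ and $\delta_j$ depend only on the first $j$ coordinates and on the absolute values of the others. The two signs in \eqref{eq:step} are independent of this information.

\section{Upper Bound Approach}\label{sec:approach}

Subsection~\ref{subsec:high} states four ingredients and deduces Theorems~\ref{thm:main} and~\ref{thm:noise}. The first two ingredients hold on any probability space and are proved in Subsection~\ref{subsec:general}.

\subsection{High-Level Approach}\label{subsec:high}

The first lemma bounds the cost of revealing one sign at each vertex.

\begin{lemma}\label{lem:sign}
Let $K,\delta$ be kernels with $0\le K\pm\delta\le1$, and put $w=\delta^2/(K(1-K))$. Let $\eps_1,\dots,\eps_n$ be independent uniform signs, independent of the points. Let $\nu$ be the law of the graph whose edges are conditionally independent with probabilities $K(x_u,x_v)+\delta(x_u,x_v)\eps_u\eps_v$. If $\cyc_3(w)\le\omega^3$ and $\cyc_4(w)\le\omega^4$, then
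\[
\TV\big(\nu,G(n,K)\big)\le(2n\omega)^{3/2}.
\]
\end{lemma}

The second lemma treats kernels which are already nearly constant. We use it to remove the absolute values.

\begin{lemma}\label{lem:flat}
Let $K$ be a $[0,1]$-valued kernel with $\E[K(x,y)\mid x]=p$ almost surely. If $\omega>0$ satisfies
\[
\E\exp\left(\frac{(K(x,y)-p)^2}{\omega\,p(1-p)}\right)\le2,
\]
then $\TV\big(G(n,K),G(n,p)\big)\lesssim(n\omega)^{3/2}$.
\end{lemma}

The geometry of the sphere enters through the next two statements.

\begin{lemma}\label{lem:M0}
Assume \eqref{eq:small}. Then $\E[M_0(x,y)\mid x]=p$, and for an absolute constant $C_0$,
\begin{equation}\label{eq:M0}
\PP\big[|M_0(x,y)-p|>C_0\theta p\big]\lesssim e^{-1/\eta}.
\end{equation}
Moreover
\begin{equation}\label{eq:mills}
e^{-\tau^2/2}\lesssim p\sqrt\ell.
\end{equation}
\end{lemma}

\begin{proposition}\label{prop:cycles}
Assume \eqref{eq:small}. For $0\le j<d$ and $k\in\{3,4\}$,
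\[
\cyc_k(w_j)\lesssim\left(\frac{p\ell}{\sqrt{(d-j)d}}\right)^k.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Deleting vertices cannot increase total variation distance. If $np<1$ we may therefore replace $n$ by $\lceil1/p\rceil$, so assume $np\ge1$. We may also assume $np\ell\le\theta_0^2d^{1/3}$, since otherwise \eqref{eq:main} is trivial for large $C$. In particular \eqref{eq:small} holds.

By \eqref{eq:step}, Lemma~\ref{lem:sign} applies with $K=M_j$, $\delta=\delta_j$ and $\nu=G(n,M_{j+1})$. Using Proposition~\ref{prop:cycles} and summing over $r=d-j$,
\begin{equation}\label{eq:sum}
\TV\big(G(n,M_d),G(n,M_0)\big)\lesssim\sum_{r=1}^d\left(\frac{np\ell}{\sqrt{rd}}\right)^{3/2}\lesssim\frac{(np\ell)^{3/2}}{\sqrt d}.
\end{equation}

Next we truncate $M_0$ while keeping its conditional means. For a kernel $f$ let
\[
\Pi f=f-\E[f\mid x]-\E[f\mid y]+\E f.
\]
The operator $\Pi$ has norm at most $4$ on both $L^1$ and $L^\infty$. Put $\kappa=M_0-p$, so that $\Pi\kappa=\kappa$, and define
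\[
K=p+\Pi\big(\kappa1_{\{|\kappa|\le C_0\theta p\}}\big).
\]
Then $\E[K\mid x]=p$ and $|K-p|\le4C_0\theta p\le p$. Lemma~\ref{lem:flat} applies with $\omega=O(\theta^2p)$ and gives
\[
\TV\big(G(n,K),G(n,p)\big)\lesssim(n\theta^2p)^{3/2}=\frac{(np\ell)^{3/2}}{\sqrt d}.
\]
Finally, $\E|M_0-K|\lesssim e^{-1/\eta}$ by \eqref{eq:M0}. Since $n\lesssim d^{1/3}/p$, the bounds \eqref{eq:couple} and \eqref{eq:negligible} give $\TV(G(n,M_0),G(n,K))\lesssim d^{-1/2}$. As $np\ell\ge\log2$, adding the three estimates proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
Constants in this proof may depend on $p$. The noisy graph is obtained from $\Geo(n,p,d)$ by resampling each pair with probability $1-q$, an operation which preserves $G(n,p)$. So for $q>1/2$ the claim follows from Theorem~\ref{thm:main}.

Let $q\le1/2$ and set $K_j=p+q(M_j-p)$, so that $G(n,K_d)=\Geo(n,p,d,q)$. If \eqref{eq:small} fails, then $d$ is bounded. In that case Lemma~\ref{lem:flat} applies to $K_d$ with $\omega=O(q^2)$ and gives the claim.

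Now assume \eqref{eq:small}. Since $K_j(1-K_j)\ge p/8$, we have $(q\delta_j)^2/(K_j(1-K_j))\lesssim q^2w_j$. As in \eqref{eq:sum}, it follows that
\[
\TV\big(G(n,K_d),G(n,K_0)\big)\lesssim(nq^2)^{3/2}/\sqrt d.
\]
By \eqref{eq:M0} and $|M_0-p|\le1$, we have $\E\exp((M_0-p)^2/\eta)\lesssim1$. Jensen's inequality gives $\E\exp((M_0-p)^2/(A\eta))\le2$ for a large constant $A$. Thus Lemma~\ref{lem:flat} applies to $K_0$ with $\omega=O(q^2\eta)$, and $\TV(G(n,K_0),G(n,p))\lesssim(nq^2)^{3/2}/\sqrt d$.
\end{proof}

\subsection{Proof of Lemmas~\ref{lem:sign} and~\ref{lem:flat}}\label{subsec:general}

\begin{proof}[Proof of Lemma~\ref{lem:sign}]
We may assume $n\omega\le1/2$. Condition on the points. For a set $H$ of edges write $w_H=\prod_{uv\in H}w(x_u,x_v)$, and let
\[
Z=\sum_{\mathcal C}w_{\mathcal C},
\]
the sum being over all cycles of the complete graph on $n$ vertices. If $\eps'$ is an independent copy of $\eps$, the products $\eps_u\eps_u'$ are again independent uniform signs. Hence the expectation in \eqref{eq:twocopy} equals
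\[
\E^\eps\prod_{u<v}\big(1+w(x_u,x_v)\eps_u\eps_v\big)=\sum_{H:\text{ all degrees even}}w_H.
\]
This is the high-temperature expansion of an Ising model. Each $H$ in the sum is an edge-disjoint union of cycles. Fixing one such decomposition for each $H$ bounds the sum by $\prod_{\mathcal C}(1+w_{\mathcal C})\le e^Z$. The conditional total variation distance is therefore at most
\[
\min\Big(1,\tfrac12\sqrt{e^Z-1}\Big)\le\sqrt Z.
\]
Averaging over the points gives $\TV(\nu,G(n,K))\le\sqrt{\E Z}$.

Since $|\delta|\le\min(K,1-K)$, we have $0\le w\le1$. So $w$ defines a self-adjoint Hilbert--Schmidt operator. If $(\lambda_i)$ are its eigenvalues, then for $k\ge4$,
\[
\cyc_k(w)=\sum_i\lambda_i^k\le\Big(\sum_i\lambda_i^4\Big)^{k/4}\le\omega^k.
\]
There are at most $n^k/(2k)$ cycles of length $k$. Thus $\E Z\le\frac16\sum_{k\ge3}(n\omega)^k\le(n\omega)^3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
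We may assume $n\omega\le1/8$. Let $(x_u')$ be an independent copy of the points and put
\[
Y_{uv}=\frac{(K(x_u,x_v)-p)(K(x_u',x_v')-p)}{p(1-p)}.
\]
The hypothesis, the inequality $2|ab|\le a^2+b^2$ and Cauchy--Schwarz give $\E e^{|Y_{uv}|/\omega}\le2$. The right side of \eqref{eq:twocopy} is $\sum_{H\ne\emptyset}\E\prod_{e\in H}Y_e$. A term vanishes if $H$ has a vertex of degree one, as one sees by integrating out that vertex.

Fix a set $V$ of $k\ge3$ vertices. Each remaining $H$ whose set of non-isolated vertices is $V$ has at least $k$ edges. Since $k\omega\le1$, these $H$ contribute at most
\[
(k\omega)^k\,\E\prod_{e\subseteq V}\Big(1+\frac{|Y_e|}{k\omega}\Big)\le(k\omega)^k\,\E\exp\Big(\frac1{k\omega}\sum_{e\subseteq V}|Y_e|\Big).
\]
Partition the pairs in $V$ into $k$ matchings, allowing an empty one. The variables within a matching are independent. H\"older's inequality with $k$ equal exponents therefore bounds the last expectation by $2^{\binom k2/k}\le2^{k/2}$. Summing over $V$, the right side of \eqref{eq:twocopy} is at most
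\[
\sum_{k\ge3}\binom nk(\sqrt2\,k\omega)^k\le\sum_{k\ge3}(4n\omega)^k\lesssim(n\omega)^3.\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:M0}}\label{sec:M0}

We assume \eqref{eq:small} in this section and the next. We first record the typical behavior of the absolute values.

\begin{lemma}\label{lem:typical}
Fix $0\le j<d$ and let $s=(d-j)/d$. With probability $1-O(e^{-1/\eta})$,
\[
\sum_{i>j}x[i]^2=s+O(\eta),\qquad\sum_{i>j}y[i]^2=s+O(\eta),\qquad\sigma_j^2=s+O(\eta),\qquad\sum_{i=1}^db_i^4\lesssim\eta^2.
\]
\end{lemma}

\begin{proof}
Write $x=g/\|g\|_2$ and $y=g'/\|g'\|_2$ for independent standard Gaussian vectors $g,g'$. For $m\in\{4,8\}$ the function $\|g\|_m$ is $1$-Lipschitz and has mean $O(d^{1/m})$. By Gaussian concentration it exceeds its mean by $\sqrt2\,d^{1/6}$ with probability at most $e^{-1/\eta}$. So we may assume that $g$ satisfies
\[
\sum_ig_i^4\lesssim d,\qquad\sum_ig_i^8\lesssim d^{4/3},\qquad\max_ig_i^2\lesssim d^{1/3},
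\]
and likewise for $g'$. By \cite[Lemma 1]{LM}, for deterministic $a_i\ge0$ and $t>0$,
\[
\PP\Big[\Big|\sum_ia_i(g_i^2-1)\Big|>2\|a\|_2\sqrt t+2\|a\|_\infty t\Big]\le2e^{-t}.
\]
Take $t=d^{1/3}$. Apply this to both $g$ and $g'$ with $a_i=1$ and with $a_i=1_{\{i>j\}}$. Apply it also to $g'$, conditionally on $g$, with $a_i=g_i^21_{\{i>j\}}$. Each deviation is $O(d^{2/3})=O(\eta d)$. Thus both squared norms are $d(1+O(\eta))$, while the sums over $i>j$ of $g_i^2$, of $g_i'^2$ and of $g_i^2g_i'^2$ are all $d(s+O(\eta))$. This gives the first three claims. The last follows from $\sum_ib_i^4\lesssim d^{-2}\sum_ig_i^4g_i'^4\lesssim d^{-2/3}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:M0}]
The vector $(\zeta_i|y[i]|)_i$ is uniform on the sphere and $(|x[i]|)_i$ is a unit vector. Hence $\E[M_0\mid x]=p$.

Fix $x,y$ satisfying the conclusions of Lemma~\ref{lem:typical} with $j=0$. In particular $\max_ib_i\lesssim\sqrt\eta$. Let $T=\sum_ib_i\zeta_i$. We use Cram\'er's change of measure. Since $\tau^2\eta\le2\theta^2$,
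\[
\log\E^\zeta e^{\tau T}=\sum_i\log\cosh(\tau b_i)=\frac{\tau^2\sigma_0^2}2+O(\tau^4\eta^2)=\frac{\tau^2}2+O(\theta^2).
\]
Under the law $\widetilde\PP$ with density proportional to $e^{\tau T}$, the signs remain independent. The mean and variance of $T$ become
\[
\sum_ib_i\tanh(\tau b_i)=\tau+O(\tau\eta),\qquad\sum_ib_i^2\big(1-\tanh^2(\tau b_i)\big)=1+O(\eta).
\]
Note that $\tau\eta\lesssim\sqrt\eta$. By the Berry--Esseen theorem, the distribution function of $T-\tau$ under $\widetilde\PP$ is uniformly within $O(\sqrt\eta)$ of the standard Gaussian one. The function $z\mapsto e^{-\tau z}1_{\{z\ge0\}}$ has variation at most $2$. Its Gaussian expectation is $e^{\tau^2/2}\overline\Phi(\tau)\asymp1/(1+\tau)$. Therefore
\[
M_0=e^{-\tau^2/2+O(\theta^2)}\,\widetilde\E\big[e^{-\tau(T-\tau)}1_{\{T\ge\tau\}}\big]=\overline\Phi(\tau)\big(1+O(\theta)\big),
\]
where we used $(1+\tau)\sqrt\eta\lesssim\theta$.

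Now average over $x,y$. The exceptional pairs have probability $O(e^{-1/\eta})$, which is $O(\theta p)$ by \eqref{eq:negligible}. It follows that $p=\overline\Phi(\tau)(1+O(\theta))$. This implies both \eqref{eq:M0} and \eqref{eq:mills}.
\end{proof}

\section{Upper Bounding the Expected Cycle Weights}\label{sec:cycles}

This section proves Proposition~\ref{prop:cycles}. We first bound $w_j$ pointwise by a Gaussian function of the distance from $S_j$ to the threshold, and then integrate this bound around a cycle. Throughout, $r=d-j$ and $s=r/d$.

\subsection{Preparatory Lemmas}

Define $\Psi(z)=\sqrt{1+z^2}\,e^{-z^2/2}$, which is decreasing in $|z|$. The next lemma bounds the influence of one coordinate on a halfspace; see \cite{KK} for related estimates. It uses the inequality of Pinelis \cite{Pinelis}: if $T=\sum_ib_i\zeta_i$ has variance $\sigma^2>0$, then
\begin{equation}\label{eq:pinelis}
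\PP[T\ge z\sigma]\lesssim\overline\Phi(z)\qquad\text{for all }z\ge0.
\end{equation}

\begin{lemma}\label{lem:influence}
Let $b_1,\dots,b_r>0$ be arbitrary, and let $\beta$ be the $\lceil r/2\rceil$-th largest of them. Put $T=\sum_ib_i\zeta_i$ and $\sigma^2=\sum_ib_i^2$. For $a\in\mathbb R$ let $M=\PP[T\ge a]$ and $\delta=\E[\zeta_11_{\{T\ge a\}}]$. Then
\[
\frac{\delta^2}{M(1-M)}\lesssim\min\left(1,\frac{(1+b_1/\beta)^2}r\right)\Psi(a/\sigma).
\]
\end{lemma}

\begin{proof}
Let $m=\min(M,1-M)$, which we may assume is positive. By symmetry $m\le\PP[T\ge|a|]$. The function $m\log(e/m)$ is increasing on $(0,1]$, so \eqref{eq:pinelis} gives
\[
m\log(e/m)\lesssim\Psi(a/\sigma).
\]
We also have $M(1-M)\ge m/2$ and $|\delta|\le m$. It therefore suffices to prove
\begin{equation}\label{eq:delta}
|\delta|\le6(1+b_1/\beta)\frac{L(m)}{\sqrt r},\qquad\text{where }L(m)=m\sqrt{\log(e/m)}.
\end{equation}
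For this we may assume $M=m$. Otherwise write $\{T<a\}$ as $\{-T\ge a'\}$ and negate all the signs, which preserves $\delta$.

Let $I=\{i:b_i\ge\beta\}$ and $W=\sum_{i\in I}\zeta_i$. For any event $A$ of positive probability and any real $\lambda$, Jensen's inequality gives $e^{\lambda\E[W\mid A]}\le e^{\lambda^2|I|/2}/\PP[A]$. Optimizing over $\lambda$ and using that $L$ is increasing on $(0,1]$, we obtain the usual level-one inequality
\begin{equation}\label{eq:level1}
|\E[W1_A]|\le\sqrt{2|I|}\,L(m)\qquad\text{whenever }\PP[A]\le m.
\end{equation}
Flipping the $i$-th sign shows that for every $t$,
\begin{equation}\label{eq:flip}
\E[\zeta_i1_{\{T\ge t\}}]=\PP[t\le T<t+2b_i,\ \zeta_i=1].
\end{equation}
For $t\ge a$ let $A_t=\{t\le T<t+2\beta\}$. Summing \eqref{eq:flip} over $i\in I$ yields
\[
\E[W1_{\{T\ge t\}}]\ge\tfrac12\E\big[(|I|+W)1_{A_t}\big].
\]
Both $\{T\ge t\}$ and $A_t$ have probability at most $m$. So \eqref{eq:level1} and $|I|\ge r/2$ give $\PP[A_t]\le6L(m)/\sqrt r$. By \eqref{eq:flip} again, $0\le\delta\le\PP[a\le T<a+2b_1]$. The last event is covered by $\lceil b_1/\beta\rceil$ events $A_t$ with $t\ge a$. This proves \eqref{eq:delta}.
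\end{proof}

\begin{lemma}\label{lem:pointwise}
For each $0\le j<d$ there is a function $\xi(x,y)\ge0$ with $\E\xi^8\lesssim1$ such that almost surely
\[
w_j\lesssim\frac\xi r\,\Psi\Big(\frac{\tau-S_j}{\sigma_j}\Big).
\]
It depends only on the directions of the vectors $(x[i])_{i>j}$ and $(y[i])_{i>j}$. Moreover $\E\sigma_j^8\lesssim s^4$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:influence} to $b_{j+1},\dots,b_d$ with $a=\tau-S_j$. Take $\xi=1$ if $r<200$, and $\xi=(1+b_{j+1}/\beta)^2$ otherwise.

The ratio $b_{j+1}/\beta$ is invariant under rescaling either vector. To bound its moments we may therefore replace the $b_i$ by independent products $|g_ig_i'|$ of standard Gaussians. These satisfy $\PP[|g_ig_i'|\le t]\le2\sqrt t$. If $\beta\le t$, then at least $r/2$ of them are at most $t$. Hence for $t\le1/64$ and $r\ge200$,
\[
\PP[\beta\le t]\le2^r(2\sqrt t)^{r/2}\le(64t)^{50}.
\]
So $\E\beta^{-32}\lesssim1$ in this normalization, and Cauchy--Schwarz gives $\E\xi^8\lesssim1$.

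Finally, $\E x[i]^8\lesssim d^{-4}$ gives $\E b_i^8\lesssim d^{-4}$ for the original weights. Minkowski's inequality then yields $\E\sigma_j^8\lesssim s^4$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cycles}}

\begin{proof}
Fix a cycle $\mathcal C$ of length $k\in\{3,4\}$. For each of its edges $e=uv$, write $S_e,\sigma_e,\xi_e$ for the values of $S_j,\sigma_j,\xi$ at $(x_u,x_v)$. Since $w_j\le1$, by \eqref{eq:negligible} we may discard any event of probability $O(e^{-1/(4\eta)})$. In particular we work on the event that the conclusions of Lemma~\ref{lem:typical} hold for all edges of $\mathcal C$. By Lemma~\ref{lem:pointwise}, it suffices to show that
\begin{equation}\label{eq:goal}
\E\prod_{e\in\mathcal C}\xi_e\Psi\Big(\frac{\tau-S_e}{\sigma_e}\Big)\lesssim(p\ell\sqrt s)^k,
\end{equation}
where the expectation is restricted to the retained event.

\medskip\noindent\emph{Case 1: $s\ge1/(3\ell)$.}
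Here an exponential moment is enough. We have $\sigma_e^2\le\bar\sigma^2$ for a deterministic $\bar\sigma^2=s+O(\eta)$, and $\bar\sigma^2\lesssim s$ because $\eta\le1/(3\ell)$. Completing the square shows that $\Psi(z)\lesssim(1+a)e^{-az+a^2/2}$ for all $a\ge0$ and $z\in\mathbb R$. Taking $a=\tau\bar\sigma$ and using $\tau^2\eta\lesssim1$, we get
\begin{equation}\label{eq:case1}
\Psi\Big(\frac{\tau-S_e}{\sigma_e}\Big)\le\Psi\Big(\frac{\tau-S_e}{\bar\sigma}\Big)\lesssim\sqrt{\ell s}\,\exp\Big(\tau S_e-\tau^2+\frac{\tau^2s}2\Big).
\end{equation}
After this substitution we drop the restriction on the expectation. The family $(\xi_e)$ is independent of $(S_e)$, because the direction of $(x[i])_{i>j}$ is independent of $(x[i])_{i\le j}$. Also $\E\prod_e\xi_e\lesssim1$ by H\"older's inequality.

It remains to bound the exponential moment of $\sum_eS_e$. Write $x_u=g_u/\|g_u\|_2$ with independent standard Gaussian vectors $g_u$, and put $\mu=\tau\sqrt d/(\E\|g_1\|_2)^2$. Then $\mu=\tau d^{-1/2}(1+O(1/d))$. The norms are independent of the directions, so
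\[
\E\Big[\mu\sum_{uv\in\mathcal C}\sum_{i\le j}g_u[i]g_v[i]\ \Big|\ x_1,\dots,x_k\Big]=\tau\sum_eS_e.
\]
Let $A$ be the adjacency matrix of $\mathcal C$, which has $\operatorname{tr}A=0$ and $\operatorname{tr}A^2=2k$. Jensen's inequality gives
\begin{equation}\label{eq:mgf}
\E e^{\tau\sum_eS_e}\le\det(I-\mu A)^{-j/2}=\exp\Big(\frac{kj\mu^2}2+O(d|\mu|^3)\Big)\lesssim e^{k\tau^2(1-s)/2},
\end{equation}
since $d|\mu|^3\lesssim\theta^3$. By \eqref{eq:case1} and \eqref{eq:mgf}, the left side of \eqref{eq:goal} is $O\big((\sqrt{\ell s}\,e^{-\tau^2/2})^k\big)$. Now apply \eqref{eq:mills}.

\medskip\noindent\emph{Case 2: $s<1/(3\ell)$.}
Here $j>d/2$, and we use anticoncentration of $(S_e)$. Write $(x_u[i])_{i\le j}=R_u\phi_u$, where $R_u\ge0$ and $\phi_u$ is uniform on $\mathbb S^{j-1}$. Condition on all coordinates with index greater than $j$. This fixes $R_u,\sigma_e,\xi_e$ and leaves the $\phi_u$ independent and uniform. On the retained event,
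\[
1/3\le R_u^2\le1,\qquad\tau\sigma_e\lesssim1.
\]

Let $\rho_{uv}=\langle\phi_u,\phi_v\rangle$ for $1\le u<v\le k$. By the cap bound we may discard the event $\max|\rho_{uv}|>\eta$. The joint density of these $\binom k2$ variables is proportional to $(\det\Gamma)^{(j-k-1)/2}$, where $\Gamma$ is their Gram matrix \cite[Theorem 5.1.3]{Muirhead}. For $\max|\rho_{uv}|\le\eta$ we have
\[
\det\Gamma=1-\sum_{u<v}\rho_{uv}^2+O(\eta^3),\qquad j\eta^3\le1.
\]
Integrating over the cube $\max|\rho_{uv}|\le j^{-1/2}$ shows that the normalizing factor is $O(j^{\binom k2/2})$. Hence on the retained region the density is at most a constant times $\prod_{u<v}\sqrt j\,e^{-j\rho_{uv}^2/2}$.

Integrate out the pairs not in $\mathcal C$ and substitute $S_{uv}=\sqrt d\,R_uR_v\rho_{uv}$. The restricted conditional law of $(S_e)_{e\in\mathcal C}$ then has density at most a constant times
\begin{equation}\label{eq:density}
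\prod_{e\in\mathcal C}e^{-(1-s)S_e^2/2}.
\end{equation}
For each edge, the substitution $S=\tau-\sigma_ez$ gives
\[
\int\Psi\Big(\frac{\tau-S}{\sigma_e}\Big)e^{-(1-s)S^2/2}\,dS\le\sigma_ee^{-(1-s)\tau^2/2}\int\Psi(z)e^{\tau\sigma_e|z|}\,dz\lesssim\sigma_ee^{-\tau^2/2},
\]
where we used $s\tau^2\lesssim1$. Finally, H\"older's inequality and Lemma~\ref{lem:pointwise} give $\E\prod_e\xi_e\sigma_e\lesssim s^{k/2}$. Together with \eqref{eq:mills}, this proves \eqref{eq:goal}.
\end{proof}

\begin{remark}\label{rem:complement}
For $p>1/2$, the complement of the graph has density $1-p$ and is obtained by thresholding $-\langle x,y\rangle$. The proofs apply to it after replacing $S_j$ by $-S_j$ and changing the sign of the increment in \eqref{eq:step}. Indeed \eqref{eq:mgf} also holds with $\mu$ replaced by $-\mu$, and \eqref{eq:density} is even. Thus Theorem~\ref{thm:main} holds for $p>1/2$ with $1-p$ in place of $p$ on the right side, and Theorem~\ref{thm:noise} holds for every $p\in(0,1)$.
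\end{remark}

\section{Proof of Theorem~\ref{thm:torus}}\label{sec:torus}

On the torus, the binary digits of each coordinate play the role of the signs. They account for all the randomness, so only Lemma~\ref{lem:sign} is needed. As in the proof of Theorem~\ref{thm:main}, we may assume $np\ge1$ and \eqref{eq:small}, with $\theta_0$ now depending on $\gamma$.

\subsection{Preparation}

Let $\mathbb G$ be $\mathbb R/\mathbb Z$ or, for the Hamming cube, its subgroup $\{0,1/2\}$. Write $|\alpha|$ for the distance from $\alpha\in\mathbb G$ to $0$. Let $f(\alpha)=c_1-c_2|\alpha|^\gamma$, with $c_1,c_2>0$ chosen so that $f$ has mean $0$ and variance $1$ at a uniform point. For some real $t$, the adjacency rule is
\[
\sum_{i=1}^df(x[i]-y[i])\ge t.
\]
Let $B=\max|f|$, and let $T_N$ be a sum of $N$ independent copies of $f(\alpha)$ with $\alpha$ uniform. Define
\[
\Lambda(\lambda)=\log\E e^{\lambda T_1},\qquad Q_{N,\lambda}(a)=e^{N\Lambda(\lambda)-\lambda a}.
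\]
Note that $\Lambda'(0)=0$, $\Lambda''(0)=1$ and $0\le\Lambda''\le B^2$.

\begin{lemma}\label{lem:tilt}
There are constants $\lambda_0>0$ and $N_0$ such that $\Lambda''\ge1/2$ on $[-\lambda_0,\lambda_0]$ and the following holds. If $N\ge N_0$, $|\lambda|\le\lambda_0$ and $a=N\Lambda'(\lambda)$, then
\[
\PP[|T_N-a|\le B]\lesssim\frac{Q_{N,\lambda}(a)}{\sqrt N},\qquad
\min\big(\PP[T_N\ge a+B],\PP[T_N<a-B]\big)\gtrsim\frac{Q_{N,\lambda}(a)}{1+|\lambda|\sqrt N}.
\]
\end{lemma}

\begin{proof}
Tilt the law by $e^{\lambda T_N}$. Then $T_N-a$ is centered, has variance of order $N$, and satisfies the Berry--Esseen theorem with error $O(N^{-1/2})$. So $[a-B,a+B]$ has tilted probability $O(N^{-1/2})$.

Let $D=\sqrt N/(1+|\lambda|\sqrt N)$. By choosing $\lambda_0$ small and $N_0$ large, we can make $D$ exceed any given constant. Then each of the intervals $(a+B,a+B+D)$ and $(a-B-D,a-B)$ has tilted probability at least a constant times $D/\sqrt N$. On all three intervals, the density of the original law with respect to the tilted one is of order $Q_{N,\lambda}(a)$. Both claims follow.
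\end{proof}

Since $\PP[T_d\ge t]=p\le1/2$, Hoeffding's inequality gives $|t|\lesssim\sqrt{d\ell}$. Hence $t=d\Lambda'(\mu)$ for some $|\mu|\lesssim\sqrt{\ell/d}$. By \eqref{eq:small} and Lemma~\ref{lem:tilt},
\begin{equation}\label{eq:mu}
|\mu|\le\lambda_0/2,\qquad d|\mu|^3\lesssim1,\qquad Q_{d,\mu}(t)\lesssim p\sqrt\ell.
\end{equation}

\subsection{Revealing the Binary Digits}

In this subsection let
\[
S_j=\sum_{i\le j}f(x[i]-y[i]),\qquad M_j(x,y)=\PP[T_{d-j}\ge t-S_j\mid x,y].
\]
Then $M_0=p$, and $G(n,M_d)$ is the geometric graph. Fix $0\le j<d$, and put $r=d-j$, $N=r-1$ and $a=t-S_j$. With $a$ held fixed, let $F(\alpha)=\PP[T_N\ge a-f(\alpha)]$. On the torus, define for $m\ge0$
\[
K_m(x,y)=2^{-m}\sum_{i=0}^{2^m-1}F\big(x[j+1]-y[j+1]+i2^{-m}\big).
\]
The function $F$ is even and monotone on each half of the circle. Its variation is at most $2\PP[|T_N-a|\le B]$. Thus $K_m$ is a kernel, $K_0=M_{j+1}$, and $K_m\to M_j$ uniformly. On the cube we use only $K_0=M_{j+1}$ and $K_1=M_j$, and take $m=0$ below.

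Let $\delta=K_m-K_{m+1}$ and $w=\delta^2/(K_{m+1}(1-K_{m+1}))$. Since $2^{m+1}\delta$ is an alternating sum of consecutive values of $F$,
\begin{equation}\label{eq:torusdelta}
|\delta|\le2^{-m}\,\PP[|T_N-a|\le B].
\end{equation}
Take independent signs $\eps_u$, and shift $x_u[j+1]$ by $2^{-m-1}$ whenever $\eps_u=-1$. This preserves the law of the points and changes $K_m(x_u,x_v)$ to
\[
K_{m+1}(x_u,x_v)+\delta(x_u,x_v)\eps_u\eps_v.
\]
So Lemma~\ref{lem:sign} compares $G(n,K_m)$ with $G(n,K_{m+1})$. The following estimate replaces Proposition~\ref{prop:cycles}.

\begin{lemma}\label{lem:toruscycles}
For $k\in\{3,4\}$, we have $\cyc_k(w)\lesssim\big(2^{-m}p\ell/\sqrt{rd}\big)^k$.
\end{lemma}

\begin{proof}
Put $z=(a-N\Lambda'(\mu))/\sqrt r$. We first show that
\begin{equation}\label{eq:toruspointwise}
w\lesssim\frac{2^{-m}\sqrt\ell}r\,Q_{N,\mu}(a)\,e^{-|z|}.
\end{equation}
Since $K_{m+1}\pm\delta\in[0,1]$, we always have $w\le2|\delta|$. Also, for $\mu'=\mu+2\,\mathrm{sign}(z)/\sqrt r$, Taylor's theorem gives
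\begin{equation}\label{eq:shift}
Q_{N,\mu'}(a)\lesssim Q_{N,\mu}(a)e^{-2|z|}.
\end{equation}

If $N<N_0$, then by \eqref{eq:torusdelta} $w$ vanishes unless $|a|\le rB=O(1)$. For such $a$, the bound $w\lesssim2^{-m}$ gives \eqref{eq:toruspointwise}.

Next suppose $N\ge N_0$ and $a=N\Lambda'(\lambda)$ with $|\lambda|\le\lambda_0$. We have $K_{m+1}\ge\PP[T_N\ge a+B]$ and $1-K_{m+1}\ge\PP[T_N<a-B]$. So Lemma~\ref{lem:tilt} and \eqref{eq:torusdelta} give
\[
w\lesssim2^{-m}r^{-1}(1+|\lambda|\sqrt r)\,Q_{N,\lambda}(a).
\]
Here $|\lambda-\mu|\sqrt r\lesssim|z|$, so $1+|\lambda|\sqrt r\lesssim\sqrt\ell\,(1+|z|)$. By convexity, $Q_{N,\lambda}(a)\le Q_{N,\mu'}(a)$. Now \eqref{eq:shift} gives \eqref{eq:toruspointwise}.

In the remaining case, $|z|\gtrsim\sqrt r$ because $|\mu|\le\lambda_0/2$. Chernoff's bound gives $w\le2|\delta|\lesssim2^{-m}Q_{N,\mu'}(a)$. Since $e^{-|z|}\lesssim1/r$, the claim again follows from \eqref{eq:shift}.

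We now integrate \eqref{eq:toruspointwise} around a $k$-cycle $\mathcal C$, writing $S_e,z_e$ for the values of $S_j,z$ on the edge $e$. The vector $(S_e)_{e\in\mathcal C}$ is a sum of $j$ independent copies of $Y=(f(\alpha_u-\alpha_v))_{uv\in\mathcal C}$, where the $\alpha_u$ are independent and uniform. The entries of $Y$ are pairwise independent, so its covariance matrix is the identity. Hence
\[
\log\E e^{\mu\sum_eY_e}=k\Lambda(\mu)+O(|\mu|^3).
\]
Let $\widetilde\E$ denote expectation after tilting by $e^{\mu\sum_eS_e}$. Since $j+N=d-1$, the bounds \eqref{eq:mu} give
\[
\E\prod_eQ_{N,\mu}(t-S_e)e^{-|z_e|}\lesssim Q_{d,\mu}(t)^k\,\widetilde\E\prod_ee^{-|z_e|}\lesssim(p\sqrt\ell)^k\,\widetilde\E\prod_ee^{-|z_e|}.
\]
It remains to show that the last expectation is $O((r/d)^{k/2})$. This is trivial if $j<d/2$, so let $j\ge d/2$.

The tilted copies of $Y$ are independent and bounded, with covariance at least $I/2$ since $\mu$ is small. Their characteristic function therefore has modulus at most $e^{-c|v|^2}$ for $|v|\le c$, where $c>0$ is a constant. Esseen's inequality \cite{Esseen} bounds the probability of any unit cube by a constant times the integral of the modulus of the characteristic function over $\{|v|\le c\}$. For the sum $(S_e)$ this gives $O(j^{-k/2})$. Summing over unit cubes yields $\widetilde\E\prod_ee^{-|z_e|}\lesssim(r/j)^{k/2}$, as required.
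\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Apply Lemmas~\ref{lem:sign} and~\ref{lem:toruscycles} for each $j$ and $m$. On the torus, use \eqref{eq:couple} to pass to the limit $m\to\infty$. This gives
\[
\TV\big(G(n,M_d),G(n,p)\big)\lesssim\sum_{r=1}^d\sum_{m\ge0}\left(\frac{2^{-m}np\ell}{\sqrt{rd}}\right)^{3/2}\lesssim\frac{(np\ell)^{3/2}}{\sqrt d}.\qedhere
\]
\end{proof}

\small
\begin{thebibliography}{DMSWX26}

\bibitem[BB24a]{BBtorus}
K. Bangachev and G. Bresler. Detection of $L_\infty$ geometry in random geometric graphs: suboptimality of triangles and cluster expansion. In \emph{COLT}, 2024.

\bibitem[BB24b]{BBfourier}
K. Bangachev and G. Bresler. On the Fourier coefficients of high-dimensional random geometric graphs. In \emph{STOC}, 2024.

\bibitem[BBH24]{BBH}
M. Brennan, G. Bresler and B. Huang. Threshold for detecting high dimensional geometry in anisotropic random geometric graphs. \emph{Random Structures Algorithms} 64, 2024.

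\bibitem[BBN20]{BBN}
M. Brennan, G. Bresler and D. Nagaraj. Phase transitions for detecting latent geometry in random graphs. \emph{Probab. Theory Related Fields} 178, 2020.

\bibitem[BDER16]{BDER}
S. Bubeck, J. Ding, R. Eldan and M. Z. R\'acz. Testing for high-dimensional geometry in random graphs. \emph{Random Structures Algorithms} 49, 2016.

\bibitem[BGPS25]{BGPS}
S. Baguley, A. G\"obel, M. Pappik and L. Schiller. Testing thresholds and spectral properties of high-dimensional random toroidal graphs via Edgeworth-style expansions. In \emph{COLT}, 2025.

\bibitem[DGLU11]{DGLU}
L. Devroye, A. Gy\"orgy, G. Lugosi and F. Udina. High-dimensional random geometric graphs and their clique number. \emph{Electron. J. Probab.} 16, 2011.

\bibitem[DMSWX26]{DMSWX}
H. Du, C. Mao, N. Sun, Y. Wu and J. Xu. Resolution of the detection threshold conjecture for random geometric graphs in the $d>n$ regime. Preprint, 2026.

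\bibitem[Eld13]{Eldan}
R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.

\bibitem[Ess66]{Esseen}
C.-G. Esseen. On the Kolmogorov--Rogozin inequality for the concentration function. \emph{Z. Wahrsch. Verw. Gebiete} 5, 1966.

\bibitem[IS03]{IS}
Yu. I. Ingster and I. A. Suslina. \emph{Nonparametric Goodness-of-Fit Testing Under Gaussian Models}. Springer, 2003.

\bibitem[KK19]{KK}
N. Keller and O. Klein. Biased halfspaces, noise sensitivity, and local Chernoff inequalities. \emph{Discrete Analysis}, 2019.

\bibitem[LM00]{LM}
B. Laurent and P. Massart. Adaptive estimation of a quadratic functional by model selection. \emph{Ann. Statist.} 28, 2000.

\bibitem[LMSY22]{LMSY}
S. Liu, S. Mohanty, T. Schramm and E. Yang. Testing thresholds for high-dimensional sparse random geometric graphs. In \emph{STOC}, 2022.

\bibitem[LR23]{LR}
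S. Liu and M. Z. R\'acz. Phase transition in noisy high-dimensional random geometric graphs. \emph{Electron. J. Stat.} 17, 2023.

\bibitem[MP12]{MP}
J. Miller and Y. Peres. Uniformity of the uncovered set of random walk and cutoff for lamplighter chains. \emph{Ann. Probab.} 40, 2012.

\bibitem[Mui82]{Muirhead}
R. J. Muirhead. \emph{Aspects of Multivariate Statistical Theory}. Wiley, 1982.

\bibitem[MWX26]{MWX}
C. Mao, Y. Wu and J. Xu. Random geometric graphs with smooth kernels: sharp detection threshold and a spectral conjecture. Preprint, 2026.

\bibitem[Pin94]{Pinelis}
I. Pinelis. Extremal probabilistic problems and Hotelling's $T^2$ test under a symmetry condition. \emph{Ann. Statist.} 22, 1994.

\bibitem[Sel22]{Sellke}
M. Sellke. Cutoff for the asymmetric riffle shuffle. \emph{Ann. Probab.} 50, 2022. arXiv:2103.05068.

\end{thebibliography}

\end{document}
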